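\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\genus}{genus}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\bs}{\mathbin{\natural}}

\begin{document}
\title[$3$--manifold groups in mapping class groups]{Characterizing the $3$--manifold groups that embed in mapping class groups}
\author{Claude}
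\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which finitely generated $3$--manifold groups are subgroups of mapping class groups of surfaces: the only obstructions are the closed Nil and Sol manifolds. The same condition decides whether such a group embeds in some $\Aut(F_n)$, embeds in some $\Out(F_n)$, or virtually embeds in a Torelli group. The main new case is that of closed graph manifolds, which need not be virtually special or virtually fibered. We show that their fundamental groups all virtually embed in the Torelli group of one fixed surface. We also prove that the class of subgroups of mapping class groups of surfaces with boundary is closed under graph products.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $S$ be a compact, connected, oriented surface. Its \emph{mapping class group} $\Mod(S)$ consists of the isotopy classes of orientation-preserving homeomorphisms that fix $\partial S$ pointwise. We write $\Sigma_g$ for the closed surface of genus $g$, and $\Sigma_g^1$ for the surface of genus $g$ with one boundary component. For these surfaces, the action on first homology gives a short exact sequence
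\[1\to\I(S)\to\Mod(S)\to\mathrm{Sp}_{2g}(\Z)\to1,\]
whose kernel is the \emph{Torelli group}. A \emph{$3$--manifold group} is the fundamental group of a connected $3$--manifold. We consider the problem of deciding which finitely generated $3$--manifold groups occur as subgroups of mapping class groups.

By geometrization, a closed orientable prime $3$--manifold is either \emph{geometric}, or \emph{mixed}, or a \emph{graph manifold}. In this paper the last two terms refer only to closed non-geometric manifolds: those with, respectively without, a hyperbolic piece in the JSJ decomposition. The problem is understood for the first two types. Solvable subgroups of mapping class groups are virtually abelian \cite{BLM}, which excludes Nil and Sol. The geometry $\widetilde{\mathrm{SL}}_2$ appears through disc-pushing subgroups. Every right-angled Artin group embeds in a mapping class group \cite{CW,Kob,CLM}, and Bridson showed that the same holds for every group that virtually embeds in a right-angled Artin group \cite{Bri}. By the theorems of Agol \cite{Agol} and Przytycki--Wise \cite{PW}, this applies to hyperbolic and mixed manifolds. Aschenbrenner, Friedl and Wilton record the resulting embeddings in \cite[(I.9)]{AFW}, with closed graph manifolds as the exception.

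The known constructions reach only some graph manifolds. Liu proved that a graph manifold group virtually embeds in a right-angled Artin group exactly when the manifold has a nonpositively curved metric \cite{Liu}, and such a metric need not exist \cite{Leeb}. If a graph manifold fibers over the circle, then the Birman exact sequence places its group in the mapping class group of the once-punctured fiber. However, there are graph manifolds with no fibered finite cover \cite{LW}, and even with no nonabelian closed surface subgroup \cite{Neu}. Wu--Ye \cite{WY} and Wise \cite{Wise} recently proved that all graph manifold groups are linear. That does not decide our problem, since Nil and Sol groups are linear too.

We show that graph manifolds give no further obstruction, and obtain a complete answer.

\begin{thmi}\label{thm:main}
For a finitely generated $3$--manifold group $G$, the following are equivalent:
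\begin{enumerate}[(I)]
\item\label{m:nilsol} No subgroup of $G$ is the fundamental group of a closed Nil or Sol manifold.
\item\label{m:solv} Every solvable subgroup of $G$ is virtually abelian.
\item\label{m:mod} $G$ embeds in $\Mod(\Sigma_g)$ for some $g\geq2$.
\item\label{m:tor} A finite-index subgroup of $G$ embeds in $\I(\Sigma_g)$ for all sufficiently large $g$.
\item\label{m:aut} $G$ embeds in $\Aut(F_n)$ for some $n$.
\item\label{m:out} $G$ embeds in $\Out(F_n)$ for some $n$.
\end{enumerate}
If $G=\pi_1M$ with $M$ closed and orientable, then these conditions hold if and only if no prime summand of $M$ is a Nil or Sol manifold.
\end{thmi}

The passage to finite index in \eqref{m:tor} is necessary, by Example \ref{ex:splice}. Graph manifolds without fibered covers are also the case left open by Belk, Fournier-Facio, Hyde and Zaremsky \cite{BFHZ} when they apply their Boone--Higman embedding of $\Aut(F_n)$ to $3$--manifold groups; item \eqref{m:aut} applies to those manifolds. In topological terms, Theorem \ref{thm:main} says the following.

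\begin{cori}\label{cor:bundle}
A closed orientable $3$--manifold is the base of an oriented $\Sigma_g$--bundle with injective monodromy, for some $g\geq2$, if and only if none of its prime summands is a Nil or Sol manifold.
\end{cori}

\begin{proof}
For $g\geq 2$, every homomorphism $\pi_1M\to\Mod(\Sigma_g)$ is the monodromy of a bundle over $M$ \cite{EE}. Now apply Theorem \ref{thm:main}.
\end{proof}

For graph manifolds we prove more, namely that a single surface serves for all of them. We have not tried to minimize its genus.

\begin{thmi}\label{thm:graph}
The fundamental group of every closed graph manifold has a finite-index subgroup that embeds in $\I(\Sigma_{58}^1)$, and hence in $\I(\Sigma_g)$ for every $g\geq59$.
\end{thmi}

The construction also gives a closure property, which handles connected sums in Theorem \ref{thm:main}. When all of the vertex groups are infinite cyclic, it is the embedding of right-angled Artin groups mentioned above.

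\begin{thmi}\label{thm:product}
Let $G$ be a graph product, over a finite graph, of groups $G_v\leq\Mod(\Sigma^1_{g_v})$. Then $G$ embeds in $\Mod(\Sigma_g^1)$ for some $g$. If $G_v\leq\I(\Sigma^1_{g_v})$ for all $v$, then $G$ embeds in $\I(\Sigma^1_g)$ for some $g$.
\end{thmi}

\begin{proof}[Sketch of proof of Theorem \ref{thm:graph}]
A finite cover of a graph manifold is a union of \emph{blocks} $X_v\times S^1$, colored black and white, such that the black fiber and the white fiber form a basis on each gluing torus. We map each block group injectively to a fixed product $B\times B$, so that white fibers go to conjugates of $(\tau,1)$ and black fibers go to conjugates of $(1,\tau)$, for one element $\tau\in B$.

The obstacle is the \emph{charge} $e_v$ of a block, which is its Euler number relative to the neighboring fibers. To overcome it we need $\tau^{e_v}$ to be a product of at most $\genus(X_v)$ commutators in the centralizer of $\tau$. For $e_v\neq0$, no nontrivial element of a right-angled Artin group has this property. The center of the Heisenberg group does, but that group lies in no mapping class group. We use the center of the disc-pushing subgroup of $\I(\Sigma_2^1)$, and pass to a cover in which every charge is small compared to the genus (Proposition \ref{prop:balanced}).

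Next we add a stable letter for each torus, commuting with a subgroup that contains $(\tau,1)$ and $(1,\tau)$. Britton's lemma then assembles the maps on the blocks into an injection (Proposition \ref{prop:embed}). It remains to realize such stable letters by mapping classes. This can be done whenever the subgroup in question is the stabilizer of finitely many based loops, by pushing a new handle along a path that spells out those loops (Proposition \ref{prop:extension}).
\end{proof}

Several of these steps have precedents. Using the two fibers on a torus as coordinates goes back to the flip manifolds of Kapovich--Leeb \cite{KL}, and Hume--Sisto \cite{HS} assign a factor to each color in their quasi-isometric embeddings into products of trees. Derbez--Wang \cite{DW} use covers with blocks of large genus to construct representations of graph manifold groups in $\widetilde{\mathrm{SL}}_2(\R)$. Making an amalgam inject by conjugating with an element that centralizes the edge group is an idea of Baumslag \cite{Bau} and Shalen \cite{Sha}. Pushing subgroups of Torelli groups were used by Johnson \cite{Joh}, and the pair of pants in Lemma \ref{lem:pants} is modeled on the label-reading maps of Crisp--Wiest \cite{CW}.

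\subsection*{Further questions}
Our proof of injectivity is algebraic, and it gives no lower bound on word length in the mapping class group.

\begin{question}
Is every group satisfying the conditions of Theorem \ref{thm:main} isomorphic to an undistorted subgroup of a mapping class group?
\end{question}

The disc-pushing subgroup does not lie in the Johnson kernel, even virtually, so the construction stops at the first term of the Johnson filtration.

\begin{question}
If a graph manifold group virtually embeds in a Johnson kernel, must the manifold admit a nonpositively curved metric?
\end{question}

\begin{question}
What is the least $g$ such that every graph manifold group virtually embeds in $\Mod(\Sigma_g)$?
\end{question}

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects the results that we quote, together with an injectivity criterion for graphs of groups. Section \ref{sec:closed} introduces closed subgroups and proves Theorem \ref{thm:product}. Section \ref{sec:decompose} constructs the finite covers, and Section \ref{sec:embed} embeds their fundamental groups. Theorems \ref{thm:main} and \ref{thm:graph} are deduced in Section \ref{sec:proofs}, and two examples follow in Section \ref{sec:examples}.

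\section{Preliminaries}\label{sec:prelim}

\subsection{Mapping class groups}
We call a surface \emph{bordered} if it is homeomorphic to $\Sigma_g^1$ with $g\geq1$. Its fundamental group is always based at a boundary point $*$, and paths are concatenated from left to right. The boundary connected sum $S\bs S'$ of two bordered surfaces is formed by gluing along boundary arcs that end at the basepoints. It is bordered, and $\pi_1(S\bs S')=\pi_1S*\pi_1S'$. Extension by the identity gives a homomorphism
\[\Mod(S)\times\Mod(S')\to\Mod(S\bs S'),\]
under which each factor acts on its own free factor and fixes the other one. It takes $\I(S)\times\I(S')$ into $\I(S\bs S')$, and it is injective by the first of the following standard facts. For items \eqref{f:faithful}--\eqref{f:U} see \cite{FM}, in particular Sections 2.3, 3.6 and 4.2. Item \eqref{f:blm} is the theorem of Birman--Lubotzky--McCarthy \cite{BLM}, combined with \eqref{f:include} in the bordered case.

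\begin{prop}\label{prop:facts}
\leavevmode
\begin{enumerate}[(i)]
\item\label{f:faithful} If $S$ is bordered, then $\Mod(S)$ acts faithfully on the free group $\pi_1S$.
\item\label{f:include} Suppose that $\chi(S)<0$ and that $S'$ is obtained by capping some boundary components of $S$ with bordered surfaces. Then $\Mod(S)\to\Mod(S')$ is injective. If $S$ is bordered, this map takes $\I(S)$ into $\I(S')$.
\item\label{f:birman} Let $R$ be bordered, let $p$ be an interior point, and let $R^\circ$ be the complement of a small open disc about $p$, with new boundary curve $\delta$. There are exact sequences
\begin{gather*}
1\to\langle T_\delta\rangle\to\Mod(R^\circ)\to\Mod(R,p)\to1,\\
1\to\pi_1(R,p)\to\Mod(R,p)\to\Mod(R)\to1.
\end{gather*}
The Dehn twist $T_\delta$ is central and has infinite order, and $\pi_1(R,p)$ is embedded by point-pushing.
\item\label{f:U} The kernel of $\Mod(\Sigma_2^1)\to\Mod(\Sigma_2)$ lies in $\I(\Sigma_2^1)$. It is the fundamental group of the unit tangent bundle of $\Sigma_2$, namely
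\[U=\langle a_1,b_1,a_2,b_2,\zeta\mid \zeta\text{ central},\ [a_1,b_1][a_2,b_2]=\zeta^2\rangle,\]
and $\zeta$ has infinite order.
\item\label{f:blm} If $S$ is closed or bordered, then every solvable subgroup of $\Mod(S)$ is virtually abelian.
\end{enumerate}
\end{prop}

We pass from a finite-index subgroup to the whole group using wreath products. Recall that if $G'$ is a finite-index normal subgroup of $G$, then $G$ embeds in $G'\wr(G/G')$.

\begin{prop}[{\cite[Proposition 5.1]{Bri}}]\label{prop:wreath}
If $S$ is bordered and $Q$ is a finite group, then $\Mod(S)\wr Q$ embeds in $\Mod(\Sigma_g)$ for some $g\geq2$.
\end{prop}

\subsection{Graph products and graphs of groups}
Given groups $L\leq B$ and $K$, we write
\[B[L,K]=B*_L(L\times K).\]
This is the quotient of $B*K$ in which $K$ is made to commute with $L$.

Let $\Lambda$ be a finite simplicial graph with a group $G_v$ at each vertex. The \emph{graph product} $G_\Lambda$ is the quotient of the free product of the $G_v$ in which adjacent vertex groups are made to commute. If $\Lambda'$ is an induced subgraph, then killing the other vertex groups retracts $G_\Lambda$ onto $G_{\Lambda'}$. We call $G_{\Lambda'}$ a \emph{standard subgroup}. We have
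\begin{equation}\label{eq:gp}
G_\Lambda=G_{\Lambda-v}[G_{\mathrm{lk}(v)},G_v]\qquad\text{and}\qquad G_{\Lambda'}=\bigcap_{v\notin\Lambda'}G_{\Lambda-v}.
\end{equation}
The first equality comes from the presentations, and the second from composing the retractions onto the groups $G_{\Lambda-v}$.

In a graph of groups we orient each edge $e$ from $e^-$ to $e^+$, and denote the edge monomorphisms by $\iota_e^\pm\colon G_e\to G_{e^\pm}$.

\begin{lem}[Injectivity criterion]\label{lem:criterion}
Let $G$ be the fundamental group of a finite connected graph of groups, and let $B$ be a group. Suppose we are given an injective homomorphism $\phi_v\colon G_v\to B$ for each vertex $v$. Suppose that for each edge $e$ we are given a subgroup $L_e\leq B$, a homomorphism $\phi_e\colon G_e\to L_e$, and elements $g_e^\pm\in B$, such that for both signs:
\begin{enumerate}[(a)]
\item\label{c:agree} $\phi_{e^\pm}(\iota_e^\pm(c))=g_e^\pm\phi_e(c)(g_e^\pm)^{-1}$ for all $c\in G_e$;
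\item\label{c:exact} if $h\in G_{e^\pm}$ and $\phi_{e^\pm}(h)\in g_e^\pm L_e(g_e^\pm)^{-1}$, then $h\in\iota_e^\pm(G_e)$.
\end{enumerate}
Then $G$ embeds in the multiple HNN extension
\[\widehat B=\langle B,\{t_e\}_e\mid [t_e,\ell]=1\text{ for all }e\text{ and all }\ell\in L_e\rangle\]
by a homomorphism that restricts on each $G_v$ to a conjugate of $\phi_v$.
\end{lem}

\begin{proof}
The path group of the graph of groups is generated by the vertex groups and the edges, with relations $e\,\iota_e^+(c)\,e^{-1}=\iota_e^-(c)$. It contains $G$ as the subgroup of loops at a base vertex \cite[\S I.5]{Serre}. By \eqref{c:agree}, the maps $\phi_v$ and the assignment $e\mapsto g_e^-t_e(g_e^+)^{-1}$ define a homomorphism from the path group to $\widehat B$.

A nontrivial element of $G$ is represented by a reduced loop $h_0e_1^{\pm1}h_1\cdots e_n^{\pm1}h_n$. If $n=0$, its image is nontrivial because the $\phi_v$ are injective. If $n>0$, its image is a word with $n$ stable letters. Consecutive letters $t_e,t_e^{-1}$ in this word come from a subword $ehe^{-1}$ with $h\in G_{e^+}-\iota_e^+(G_e)$. The element between them is $(g_e^+)^{-1}\phi_{e^+}(h)g_e^+$, which lies outside $L_e$ by \eqref{c:exact}. The same reasoning applies to consecutive letters $t_e^{-1},t_e$. By Britton's lemma, the image is nontrivial.
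\end{proof}

\subsection{$3$--manifolds}
We use geometrization and the basic properties of the eight geometries, for which see \cite{AFW,Scott83}. Recall our convention that mixed manifolds and graph manifolds are closed, orientable, prime and non-geometric.

\begin{prop}\label{prop:special}
Let $M$ be a closed orientable $3$--manifold that is mixed, or is modeled on $S^3$, $S^2\times\R$, $\mathbb E^3$, $\mathbb H^2\times\R$ or $\mathbb H^3$. Then a finite-index subgroup of $\pi_1M$ embeds in a finitely generated right-angled Artin group.
\end{prop}

\begin{proof}
In the hyperbolic and mixed cases, $\pi_1M$ is virtually special by \cite{Agol} and \cite{PW} respectively. So it virtually embeds in a right-angled Artin group, and the image involves only finitely many generators. In the other cases $\pi_1M$ is virtually trivial, $\Z$, $\Z^3$ or $\pi_1\Sigma_g\times\Z$, and $\pi_1\Sigma_g$ embeds in a right-angled Artin group \cite{CW}.
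\end{proof}

\begin{prop}[{\cite[Lemma 2.1]{KL}; see also \cite{LW}}]\label{prop:KL}
Every graph manifold has a finite cover that is cut, by a nonempty finite family of disjoint tori, into pieces $X\times S^1$ with $X$ a compact orientable surface of genus at least $2$. On each of these tori, the fibers from the two sides generate a finite-index subgroup of the fundamental group.
\end{prop}

\section{Closed subgroups}\label{sec:closed}

In this section, $\G$ stands either for $\Mod$ throughout or for $\I$ throughout.

\begin{defn}[Realization, closed subgroup]\label{defn:closed}
A \emph{realization} of a group $B$ is an injective homomorphism $\rho\colon B\to\G(S)$ with $S$ bordered. Its \emph{genus} is the genus of $S$. A subgroup $L\leq B$ is \emph{closed} for $\rho$ if there is a finite set $\Omega\subset\pi_1S$ such that
\[L=\{b\in B:\rho(b)(\alpha)=\alpha\text{ for all }\alpha\in\Omega\}.\]
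\end{defn}

Finite intersections of closed subgroups are closed. The whole group is closed, and so is the trivial subgroup, by Proposition \ref{prop:facts}.\eqref{f:faithful}. Two realizations of $B$, on $S$ and $S'$, have a \emph{sum}, which is the diagonal realization on $S\bs S'$. A subgroup that is closed for either of them is closed for the sum.

The next lemma restates the Birman exact sequence with a handle in place of the marked point. This keeps us among bordered surfaces, so that the construction can be repeated.

\begin{lem}[Pushing a handle]\label{lem:push}
Let $R$ be bordered, and let $R^+=R\bs\Sigma_1^1$. There are a group $E$ with $\G(R)\leq E\leq\G(R^+)$, an epimorphism $\kappa\colon E\to\pi_1R\rtimes\G(R)$, and an element $d\in\pi_1R^+$ such that:
\begin{enumerate}
\item\label{p:kernel} the kernel of $\kappa$ is central and infinite cyclic;
\item\label{p:section} every $f\in\G(R)$ satisfies $\kappa(f)=(1,f)$ and $f(d)=d$;
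\item\label{p:stab} if $f\in E$ fixes $d$, then the first coordinate of $\kappa(f)$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Remove an open boundary collar from the summand $\Sigma_1^1$, leaving a one-holed torus $H$ with boundary $\delta$. Let $R^\circ=R^+-\operatorname{int}H$. Choose an arc $a$ across the collar from $*$ to $\delta$, and put $d=a\delta a^{-1}$. Then $\pi_1R^\circ=\pi_1R*\langle d\rangle$, and this group injects into $\pi_1R^+$. By Proposition \ref{prop:facts}.\eqref{f:include}, we have
\[\Mod(R)\leq\Mod(R^\circ)\leq\Mod(R^+).\]
Capping $\delta$ with a disc centered at a point $p$ turns $R^\circ$ into the boundary sum of $R$ and a disc, which we identify with $R$. On fundamental groups, this kills $d$.

For $f\in\Mod(R^\circ)$, let $\bar f$ be its image in $\Mod(R)$. Let $v(f)\in\pi_1R^\circ$ be the class of the loop $a\cdot f(a)^{-1}$, and let $w(f)$ be its image in $\pi_1R$. We have $v(ff')=v(f)\,f(v(f'))$, so
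\[\kappa(f)=(w(f),\bar f)\]
defines a homomorphism $\Mod(R^\circ)\to\pi_1R\rtimes\Mod(R)$. It kills $T_\delta$, since $v(T_\delta)=d^{\pm1}$, and therefore factors through $\Mod(R,p)$. Extend $a$ to $p$, and use this arc to identify $\pi_1(R,p)$ with $\pi_1R$. Pushing $p$ around a loop $\gamma$ takes the arc to a path homotopic in $R$ to $a\gamma$, so this push is sent to $(\gamma^{-1},1)$. By Proposition \ref{prop:facts}.\eqref{f:birman}, the induced map $\Mod(R,p)\to\pi_1R\rtimes\Mod(R)$ is an isomorphism. Thus $\kappa$ is onto and has kernel $\langle T_\delta\rangle$.

Let $E=\{f\in\Mod(R^\circ):\bar f\in\G(R)\}$. When $\G=\I$, we must check that $E\leq\I(R^+)$. The group $H_1(R^+)$ is generated by the images of $H_1(H)$ and $H_1(R^\circ)$. An element $f\in E$ is the identity on $H$. The image of $H_1(R^\circ)$ is $H_1(R^\circ)/\langle[\delta]\rangle=H_1(R)$, on which $f$ acts as $\bar f$ does, hence trivially.

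This proves \eqref{p:kernel}. Elements of $\G(R)$ fix $a$ and $\delta$ pointwise, which gives \eqref{p:section}. Finally, every $f\in E$ satisfies $f(d)=v(f)^{-1}\,d\,v(f)$. If $f(d)=d$, then $v(f)$ centralizes $d$ in $\pi_1R*\langle d\rangle$. Hence $v(f)\in\langle d\rangle$ and $w(f)=1$, which is \eqref{p:stab}.
\end{proof}

\begin{prop}[Extending a closed subgroup]\label{prop:extension}
Let $\rho$ be a realization of $B$ of genus $g$, let $L\leq B$ be closed for $\rho$, and let $F$ be a free group of finite or countable rank. Then $B[L,F]$ has a realization $\widehat\rho$ of genus $g+2$. Every subgroup of $B$ that is closed for $\rho$, including $B$ itself, is closed in $B[L,F]$ for $\widehat\rho$.
\end{prop}

\begin{proof}
Identify $B$ with its image in $\G(S)$, and let $L$ be the pointwise stabilizer of the nontrivial elements $\alpha_1,\ldots,\alpha_m\in\pi_1S$. Put $R=S\bs\Sigma_1^1$. Then $B\leq\G(R)$, and $\pi_1R=\pi_1S*\langle\xi\rangle*\langle\eta\rangle$ with $\xi$ and $\eta$ fixed by $B$. Let $\{t_i\}_{i\in J}$ be a basis of $F$, where $J\subseteq\Z$.

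\textbf{An embedding in $\pi_1R\rtimes\G(R)$.} Define
\[u=\alpha_1\xi\alpha_2\xi\cdots\alpha_m\xi,\qquad w_i=(u\xi^i)\,\eta\,(u\xi^i)^{-1}\quad(i\in J).\]
By the normal form in a free product, $b\in B$ fixes $u$ if and only if it fixes every $\alpha_k$, that is, if and only if $b\in L$. The exponent sum of $\xi$ in $b(u)\xi^i$ is $m+i$. Hence the elements $b(u)\xi^i$ of $\pi_1S*\langle\xi\rangle$ are distinct for distinct pairs $(bL,i)\in B/L\times J$. The normal closure of $\eta$ in $\pi_1R$ has free basis $\{h\eta h^{-1}:h\in\pi_1S*\langle\xi\rangle\}$. So the elements $b(w_i)$, indexed by $B/L\times J$, freely generate a subgroup of $\pi_1R$.

Comparing presentations shows that $B[L,F]=W\rtimes B$, where $W$ is free on the elements $bt_ib^{-1}$, again indexed by $B/L\times J$. Therefore
\[\theta\colon B[L,F]\to\pi_1R\rtimes\G(R),\qquad\theta(b)=(1,b),\quad\theta(t_i)=(w_i,1)\]
is an injective homomorphism. Moreover, $\theta(x)$ has trivial first coordinate only when $x\in B$.

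\textbf{Lifting.} Take $R^+$, $E$, $\kappa$ and $d$ from Lemma \ref{lem:push}, and note that $R^+$ has genus $g+2$. Choose $\widetilde w_i\in E$ with $\kappa(\widetilde w_i)=(w_i,1)$. For $\ell\in L$, the commutator $c=[\widetilde w_i,\ell]$ lies in $\ker\kappa$, so it is central. The group $\langle\widetilde w_i,\ell\rangle$ is thus nilpotent, and so it is virtually abelian by Proposition \ref{prop:facts}.\eqref{f:blm}. Hence for some $n\geq1$ we have
\[1=[\widetilde w_i^{\,n},\ell^n]=c^{n^2}.\]
Since $\ker\kappa$ is torsion-free, $c=1$. So $b\mapsto b$ and $t_i\mapsto\widetilde w_i$ define a homomorphism $\widehat\rho\colon B[L,F]\to E$. It is injective because $\kappa\circ\widehat\rho=\theta$.

\textbf{Closed subgroups.} By Lemma \ref{lem:push}.\eqref{p:section}, $B$ fixes $d$. Conversely, if $\widehat\rho(x)$ fixes $d$, then $\theta(x)$ has trivial first coordinate by Lemma \ref{lem:push}.\eqref{p:stab}, so $x\in B$. Thus $B$ is the stabilizer of $d$. Finally, $B$ acts on $\pi_1S\leq\pi_1R^+$ through $\rho$. So the pointwise stabilizer in $B$ of a set $\Omega\subset\pi_1S$ equals the pointwise stabilizer in $B[L,F]$ of $\Omega\cup\{d\}$.
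\end{proof}

The free group can be replaced by any group that has a realization.

\begin{lem}\label{lem:vertex}
Suppose that $H$ has a realization of genus $g$ for which $L\leq H$ is closed, and that $K$ has a realization of genus $g'$. Then $H[L,K]$ has a realization of genus $g+g'+2$ for which $H$ is closed.
\end{lem}

\begin{proof}
Realize $B=H\times K$ on the boundary sum of the two surfaces. The subgroup $L=L\times1$ is closed, since we can add a basis for the fundamental group of the second surface to the set that defines $L$. By Proposition \ref{prop:extension}, $B[L,\langle t\rangle]$ has a realization $\widehat\rho$ of genus $g+g'+2$ for which $B$ is closed. Both $t$ and $K$ commute with $L$, so there is a homomorphism
\[\psi\colon H[L,K]\to B[L,\langle t\rangle],\qquad \psi(h)=h\ \ (h\in H),\qquad\psi(k)=tkt^{-1}\ \ (k\in K).\]
Write an element outside $H$ as $h_0k_1h_1\cdots k_nh_n$, with $h_i\in H$, $k_i\in K$ and $n\geq1$ minimal. By minimality, each $k_i$ is nontrivial and $h_i\notin L$ for $0<i<n$. Its image $h_0tk_1t^{-1}h_1\cdots tk_nt^{-1}h_n$ lies outside $B$ by Britton's lemma. So $\psi^{-1}(B)=H$. Since $\psi$ is injective on $H$, it is injective, and $\widehat\rho\circ\psi$ is the required realization.
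\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We show, by induction on the number of vertices, that $G_\Lambda$ has a realization for which all standard subgroups are closed. This is clear for the empty graph. Otherwise, let $v$ be a vertex. By induction, $G_{\Lambda-v}$ has a realization for which $G_{\mathrm{lk}(v)}$ is closed. By \eqref{eq:gp} and Lemma \ref{lem:vertex}, $G_\Lambda$ has a realization $\rho_v$ for which $G_{\Lambda-v}$ is closed. All of the groups $G_{\Lambda-v}$ are closed for the sum of the $\rho_v$. By \eqref{eq:gp}, so are all standard subgroups.
\end{proof}

\section{Decomposing graph manifolds}\label{sec:decompose}

\begin{defn}[Plumbing, charge, balanced]\label{defn:balanced}
A \emph{plumbing} is a closed connected $3$--manifold, cut by a nonempty finite family of disjoint tori into \emph{blocks} $X_v\times S^1$, with the following data and properties.
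\begin{itemize}
\item Each $X_v$ is a compact oriented surface of genus at least $2$. The circle factor of each block is oriented, and its class $z_v$ is the \emph{fiber}.
\item The blocks are colored black and white, and each torus has a block of each color adjacent to it.
\item On each torus, the two fibers form a basis of the fundamental group.
\end{itemize}
We impose no compatibility between the orientations of different blocks.

Fix a block and number its boundary tori. On the $j$-th torus, let $c_j$ be the class of the boundary curve of $X_v\times\{\mathrm{pt}\}$, with the boundary orientation, and let $y_j$ be the fiber of the block on the other side. Both $\{c_j,z_v\}$ and $\{y_j,z_v\}$ are bases, so
\begin{equation}\label{eq:gluing}
c_j=y_j^{\varepsilon_j}z_v^{m_j}\qquad\text{with }\varepsilon_j\in\{\pm1\}\text{ and }m_j\in\Z.
\end{equation}
The \emph{charge} of the block is $e_v=\sum_jm_j$. The plumbing is \emph{balanced} if every block satisfies
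\[\sum_j\varepsilon_j=0,\qquad e_v\in2\Z,\qquad |e_v|\leq\genus(X_v).\]
\end{defn}

\begin{prop}\label{prop:balanced}
Every graph manifold is finitely covered by a balanced plumbing.
\end{prop}

\begin{proof}
Start with the cover from Proposition \ref{prop:KL}, and orient the two factors of each piece. If the dual graph is not bipartite, pass to the cover induced by its bipartite double cover. We can then color the pieces black and white as required.

\textbf{Making the charges small.} On the $j$-th boundary torus of a piece $X\times S^1$ with fiber $z$, write the neighboring fiber as $y_j=c_j^{q_j}z^{r_j}$. Here $q_j\neq0$, because the two fibers are independent. Choose $N\geq1$ such that $N\geq\sum_j|r_j|$ for every piece.

Cap the $j$-th boundary curve of $X$ by a disc with a cone point of order $N|q_j|$. The resulting orbifold is hyperbolic, so it is finitely covered by a closed surface. Removing the preimages of the discs gives a connected cover $\widetilde X\to X$, of some degree $D$, in which every boundary curve over the $j$-th one has degree $N|q_j|$. The Riemann--Hurwitz formula gives
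\[2\genus(\widetilde X)-2\geq D\,(2\genus(X)-2)\geq2D,\]
so $\genus(\widetilde X)>D$. Let $\widetilde X\times S^1\to X\times S^1$ be the product of this cover with the $N$--fold cover of the circle. Every boundary torus over the $j$-th one corresponds to the subgroup
\[\langle c_j^{N|q_j|},z^N\rangle=\langle y_j^N,z^N\rangle.\]
The right-hand side is symmetric in the two fibers. So the two sides of each torus induce the same cover of it.

Take enough copies of each covering piece that the total degree is the same over every piece. Over each torus, the two sides then have equally many boundary components, and these are all isomorphic as covers. Glue them in pairs by isomorphisms of covers, and take a connected component. The result is a finite cover. It is a plumbing, since the fibers $y_j^N$ and $z^N$ form a basis on each torus.

In this plumbing, a boundary curve over the $j$-th one has $|m|=|r_j|$ in \eqref{eq:gluing}, because $y_j^N=(c_j^{N|q_j|})^{\pm1}(z^N)^{r_j}$. There are at most $D/N$ such curves in $\widetilde X$. So the charge of the block has absolute value at most $(D/N)\sum_j|r_j|\leq D$. We have obtained a plumbing in which every block satisfies
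\begin{equation}\label{eq:small}
|e_v|\leq\genus(X_v)-1.
\end{equation}

\textbf{Balancing the signs.} For each black block, choose a connected double cover $\widehat X_v\to X_v$ that is trivial over every boundary curve. One exists because $X_v$ has positive genus. Take one copy of each $\widehat X_v\times S^1$ and two copies of each white block. Over each torus there are two black boundary tori and two white ones, all of degree one. Gluing them in pairs gives a connected double cover, which is again a plumbing. Lift all orientations, and then reverse the orientation of the fiber in the second copy of every white block.

At a black block, each pair $(\varepsilon_j,m_j)$ is replaced by the two pairs $(\varepsilon_j,m_j)$ and $(-\varepsilon_j,m_j)$. So the signs now sum to zero, the charge is $2e_v$, and the genus is $2\genus(X_v)-1$. By \eqref{eq:small}, the black blocks satisfy all three conditions of Definition \ref{defn:balanced}. At a white block, the genus and the signs $\varepsilon_j$ are unchanged, and the charge changes at most by a sign.

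Now repeat this step with the colors exchanged. The white blocks then satisfy the three conditions. The black blocks still satisfy them, by the last sentence of the previous paragraph.
\end{proof}

\section{Embeddings in the balanced case}\label{sec:embed}

From now on, realizations take values in Torelli groups. We define one group $\Pi$, show that it has a realization, and embed the fundamental group of every balanced plumbing in it.

\subsection{The target group}
Let $U_1$ and $U_2$ be copies of the group $U$ from Proposition \ref{prop:facts}.\eqref{f:U}, and let $\zeta_i\in U_i$ be the copy of $\zeta$. Let $\langle s\rangle$ be infinite cyclic, and put $A=(U_1\times U_2)*\langle s\rangle$. We use the subgroups
\[L_0=U_1\times U_2,\qquad L_1=U_1*\langle s\rangle,\qquad L_2=U_2*\langle s\rangle\]
and the element $\tau=\zeta_1\zeta_2$, which is central in $L_0$ and has infinite order. The defining relation of $U$, applied in the diagonal of $L_0$, writes $\tau^2$ as a product of two commutators. Hence:
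\begin{equation}\label{eq:commutators}
\text{for every even $e$, the element $\tau^e$ is a product of $|e|$ commutators in $L_0$.}
\end{equation}
Let $F$ be free of countably infinite rank. Using a new copy of $F$ each time, define
\[B=A[L_0,F][L_1,F][L_2,F],\qquad \Pi=(B\times B)[L_0\times L_0,F].\]
Any multiple HNN extension of $A$ by finitely many letters, each commuting with one of $L_0,L_1,L_2$, is a retract of $B$, and so embeds in $B$. In the same way, any such extension of $B\times B$ by letters commuting with $L_0\times L_0$ embeds in $\Pi$.

\begin{prop}\label{prop:target}
The group $\Pi$ embeds in $\I(\Sigma^1_{58})$.
\end{prop}

\begin{proof}
The group $U$ has a realization of genus $2$. By Proposition \ref{prop:extension}, $L_1=U_1[1,\langle s\rangle]$ has a realization of genus $4$ for which $U_1$ is closed. Since $A=L_1[U_1,U_2]$, Lemma \ref{lem:vertex} gives a realization of $A$ of genus $8$ for which $L_1$ is closed. By symmetry, there is one of genus $8$ for which $L_2$ is closed. Also, $L_0$ has a realization of genus $4$, so $A=L_0[1,\langle s\rangle]$ has one of genus $6$ for which $L_0$ is closed. The sum of these three realizations has genus $22$, and $L_0$, $L_1$ and $L_2$ are all closed for it.

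Three applications of Proposition \ref{prop:extension} give a realization of $B$ of genus $28$, and the subgroups $L_i$ stay closed at each step. So $B\times B$ has a realization of genus $56$ for which $L_0\times L_0$ is closed. One more application gives a realization of $\Pi$ of genus $58$.
\end{proof}

\subsection{Surface subgroups with prescribed boundary}
We build surfaces in $B$ out of copies of one pair of pants in $A$. Put
\[p_0=\tau,\qquad p_1=\zeta_1^{-1}s,\qquad p_2=s^{-1}\zeta_2^{-1},\]
so that $p_0p_1p_2=1$, and let $P=\langle p_0,p_1,p_2\rangle\leq A$.

\begin{lem}\label{lem:pants}
The group $P$ is free on $p_0$ and $p_1$, and $P\cap L_i=\langle p_i\rangle$ for $i=0,1,2$.
\end{lem}

\begin{proof}
Let $i\in\{1,2\}$. The element $p_i$ is the product of $s^{\pm1}$ and an element of $U_i$. Hence
\[A=L_0*\langle p_i\rangle,\qquad L_i=U_i*\langle p_i\rangle,\qquad P=\langle\tau\rangle*\langle p_i\rangle.\]
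In particular, $P$ is free on $p_0$ and $p_i$. The normal form in $L_0*\langle p_i\rangle$ shows that $P\cap L_0=\langle\tau\rangle$ and that $P\cap L_i=(\langle\tau\rangle\cap U_i)*\langle p_i\rangle$. Finally, $\langle\tau\rangle\cap U_i$ is trivial.
\end{proof}

\begin{lem}\label{lem:surface}
Let $X$ be a compact oriented surface of genus $g\geq1$ with $2n\geq2$ boundary curves. Let $c_1,\ldots,c_{2n}\in\pi_1X$ represent these curves, with the boundary orientation, and let $\varepsilon_1,\ldots,\varepsilon_{2n}\in\{\pm1\}$ sum to zero. Then there is an injective homomorphism $f\colon\pi_1X\to B$ such that $f(c_j)$ is conjugate to $\tau^{\varepsilon_j}$ for every $j$.
\end{lem}

\begin{proof}
Let $Y$ be an oriented pair of pants. Identify $\pi_1Y$ with $P$ so that the oriented boundary curves $\partial_0,\partial_1,\partial_2$ represent $p_0,p_1,p_2$. Put $k=n+g-1$. For $i\in\Z/k$, take a copy $Y_i^+$ of $Y$ and a copy $Y_i^-$ with the opposite orientation. Using identity maps, glue:
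\begin{itemize}
\item $Y_i^+$ to $Y_i^-$ along $\partial_1$, for all $i$;
\item $Y_i^-$ to $Y_{i+1}^+$ along $\partial_2$, for all $i$;
\item $Y_i^+$ to $Y_i^-$ along $\partial_0$, for $g-1$ values of $i$.
\end{itemize}
The result is a connected oriented surface with Euler characteristic $-2k$ and $2n$ boundary curves, so its genus is $g$. With the boundary orientation, $n$ of these curves represent $p_0$ in their pairs of pants, and the other $n$ represent $p_0^{-1}$. Identify the surface with $X$ by an orientation-preserving homeomorphism under which the curves of the first kind are those with $\varepsilon_j=1$.

This splits $\pi_1X$ as a graph of groups. Each vertex group is a copy of $P$, and an edge coming from $\partial_i$ identifies $p_i$ in one copy with $p_i$ in another. Apply Lemma \ref{lem:criterion} with target $A$. Take the maps $\phi_v$ and $\phi_e$ to be the inclusions, take $g_e^\pm=1$, and take $L_e=L_i$ for an edge coming from $\partial_i$. Condition \eqref{c:agree} is immediate, and condition \eqref{c:exact} is Lemma \ref{lem:pants}. We obtain an embedding of $\pi_1X$ in a subgroup of $B$. On each vertex group it is conjugate to the inclusion of $P$, so it has the required values on the boundary.
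\end{proof}

\subsection{Assembling the blocks}

\begin{prop}\label{prop:embed}
If $M$ is a balanced plumbing, then $\pi_1M$ embeds in $\Pi$.
\end{prop}

\begin{proof}
The decomposition of $M$ splits $\pi_1M$ as a graph of groups. Its vertex groups are $G_v=\pi_1X_v\times\langle z_v\rangle$, and its edge groups are the fundamental groups of the tori. We apply Lemma \ref{lem:criterion} with target $B\times B$, and with $L_e=L_0\times L_0$ for every edge.

\textbf{The tori.} Each edge group has a basis consisting of a white fiber and a black fiber. Let $\phi_e$ send the white fiber to $(\tau,1)$ and the black fiber to $(1,\tau)$.

\textbf{The blocks.} Fix a block, let $g=\genus(X_v)$, and use the notation of Definition \ref{defn:balanced}. Choose a standard presentation
\[\pi_1X_v=\Big\langle a_1,b_1,\ldots,a_g,b_g,c_1,\ldots,c_{2n}\ \Big|\ \prod_{i=1}^g[a_i,b_i]=c_1\cdots c_{2n}\Big\rangle.\]
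We may take the edge subgroups of $G_v$ to be the groups $\langle c_j,z_v\rangle=\langle y_j,z_v\rangle$.

The signs $\varepsilon_j$ sum to zero. So Lemma \ref{lem:surface} gives an injective homomorphism $f\colon\pi_1X_v\to B$ and elements $g_j\in B$ with
\[f(c_j)=g_j\tau^{\varepsilon_j}g_j^{-1}.\]
The charge $e_v=\sum_jm_j$ is even and satisfies $|e_v|\leq g$. So by \eqref{eq:commutators}, $\tau^{e_v}$ is a product of $g$ commutators in $L_0$, some of which may be trivial. Sending the $a_i$ and $b_i$ to the entries of these commutators, we obtain a homomorphism $u\colon\pi_1X_v\to L_0$ with
\[u(c_j)=\tau^{m_j}.\]
For $h\in\pi_1X_v$ and $k\in\Z$, define
\[\phi_v(hz_v^k)=\begin{cases}\big(f(h),\ u(h)\tau^k\big)&\text{if $v$ is black},\\ \big(u(h)\tau^k,\ f(h)\big)&\text{if $v$ is white}.\end{cases}\]
This is a homomorphism because $\tau$ is central in $L_0$. It is injective because $f$ is injective and $\tau$ has infinite order.

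\textbf{The two conditions.} Suppose that $v$ is black. The white case is the same, with the coordinates exchanged. We have $\phi_v(z_v)=(1,\tau)$, and \eqref{eq:gluing} gives
\[\phi_v(y_j^{\varepsilon_j})=\phi_v(c_jz_v^{-m_j})=(g_j\tau^{\varepsilon_j}g_j^{-1},1).\]
So on the $j$-th edge subgroup, $\phi_v$ is the conjugate of $\phi_e$ by $(g_j,1)$. This is condition \eqref{c:agree}.

Now suppose that $\phi_v(hz_v^k)\in g_jL_0g_j^{-1}\times L_0$. Since $\tau$ is central in $L_0$, the element $f(h)$ commutes with $f(c_j)$. As $f$ is injective, $h$ commutes with $c_j$. The surface $X_v$ has at least two boundary curves, so $c_j$ belongs to a basis of the free group $\pi_1X_v$. Therefore $h\in\langle c_j\rangle$, and $hz_v^k$ lies in the $j$-th edge subgroup. This is condition \eqref{c:exact}.

By Lemma \ref{lem:criterion}, $\pi_1M$ embeds in an extension of $B\times B$ by finitely many stable letters commuting with $L_0\times L_0$, and hence in $\Pi$.
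\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:graph}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
By Proposition \ref{prop:balanced}, the manifold is finitely covered by a balanced plumbing. The fundamental group of this cover embeds in $\Pi$ by Proposition \ref{prop:embed}, and so in $\I(\Sigma_{58}^1)$ by Proposition \ref{prop:target}. For $g\geq59$, cap the boundary with $\Sigma^1_{g-58}$ and apply Proposition \ref{prop:facts}.\eqref{f:include}.
\end{proof}

Let $\T$ be the class of groups having a finite-index subgroup that embeds in $\I(S)$ for some bordered $S$. This class is closed under subgroups and finite-index overgroups. By Theorem \ref{thm:product}, it contains all finitely generated right-angled Artin groups, and hence all finitely generated virtually abelian groups.

\begin{lem}\label{lem:free}
If $G_1,\ldots,G_k\in\T$, then $G_1*\cdots*G_k\in\T$.
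\end{lem}

\begin{proof}
Choose finite-index normal subgroups $G_i'\leq G_i$ that embed in Torelli groups of bordered surfaces. The kernel of $G_1*\cdots*G_k\to\prod_iG_i/G_i'$ has finite index. By the Kurosh theorem, it is a free product of finitely many groups, each infinite cyclic or isomorphic to some $G_i'$. Apply Theorem \ref{thm:product} to a graph with no edges.
\end{proof}

\begin{lem}\label{lem:prime}
Let $M$ be a closed orientable prime $3$--manifold that is not a Nil or Sol manifold. Then $\pi_1M\in\T$.
\end{lem}

\begin{proof}
By geometrization, Proposition \ref{prop:special} and Theorem \ref{thm:graph}, only the geometry $\widetilde{\mathrm{SL}}_2$ remains. In that case $M$ is finitely covered by an oriented circle bundle over some $\Sigma_h$, with $h\geq2$ and Euler number $e\neq0$. The fundamental group of this bundle is
\[U_{h,e}=\Big\langle a_1,b_1,\ldots,a_h,b_h,z\ \Big|\ z\text{ central},\ \prod_i[a_i,b_i]=z^e\Big\rangle.\]
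The subgroup generated by the $a_i$, the $b_i$ and $z^e$ has index $|e|$ and is isomorphic to $U_{h,1}$. On the other hand, $\Sigma_h$ covers $\Sigma_2$, so $U$ contains $U_{h,2h-2}$, and hence also contains $U_{h,1}$. Thus a finite-index subgroup of $\pi_1M$ embeds in $U\leq\I(\Sigma_2^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that each of the six conditions is equivalent to $G\in\T$.

\textbf{Condition \eqref{m:nilsol} implies $G\in\T$.} After passing to a subgroup of index at most two, and using the compact core theorem \cite{Scott73}, we may assume that $G$ is the fundamental group of a compact orientable $3$--manifold. A manifold with boundary is a retract of its double. So in all cases $G\leq\pi_1N$ for a closed orientable $N$. Let $N_1,\ldots,N_k$ be the prime summands of $N$. By the Kurosh theorem and finite generation, $G$ is a free product of finitely many groups, each infinite cyclic or isomorphic to a subgroup $H$ of some $\pi_1N_i$.

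If $N_i$ is not a Nil or Sol manifold, then $H\in\T$ by Lemma \ref{lem:prime}. Otherwise, $\pi_1N_i$ is virtually polycyclic of Hirsch length $3$, and $H$ has infinite index in it by \eqref{m:nilsol}. Then $H$ is virtually polycyclic of Hirsch length at most $2$. So it is finitely generated and virtually abelian, and again $H\in\T$. Lemma \ref{lem:free} gives $G\in\T$.

\textbf{Groups in $\T$ satisfy \eqref{m:mod}--\eqref{m:out}.} Let $G'$ be a finite-index normal subgroup of $G$ that embeds in $\I(S)$, with $S$ bordered, and put $Q=G/G'$. Capping $S$ gives \eqref{m:tor}, by Proposition \ref{prop:facts}.\eqref{f:include}. The group $G$ embeds in $\Mod(S)\wr Q$, so Proposition \ref{prop:wreath} gives \eqref{m:mod}. By Proposition \ref{prop:facts}.\eqref{f:faithful}, this wreath product acts faithfully on the free product of $|Q|$ copies of $\pi_1S$, which gives \eqref{m:aut}. Finally, \eqref{m:aut} implies \eqref{m:out}, since $\Aut(F_n)$ embeds in $\Out(F_{n+1})$ by fixing the new generator.

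\textbf{The remaining implications.} Each of \eqref{m:mod} and \eqref{m:tor} implies \eqref{m:solv}, by Proposition \ref{prop:facts}.\eqref{f:blm}. Solvable subgroups of $\Out(F_n)$ are virtually abelian \cite{Ali,BFH}, so \eqref{m:out} also implies \eqref{m:solv}. Closed Nil and Sol manifold groups are virtually solvable and not virtually abelian, so \eqref{m:solv} implies \eqref{m:nilsol}. This proves the equivalence.

Suppose finally that $G=\pi_1M$ with $M$ closed and orientable. A Nil or Sol summand of $M$ violates \eqref{m:nilsol}. If there is no such summand, then $G\in\T$ by Lemmas \ref{lem:free} and \ref{lem:prime}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Neither virtually special nor virtually fibered]\label{ex:link}
Let $2\leq k<g$. Take two disc bundles of Euler number $-k$ over $\Sigma_g$, plumb them at one point, and let $M$ be the boundary. Then $M$ is a graph manifold. It is a plumbing in the sense of Definition \ref{defn:balanced}, with two blocks $\Sigma_g^1\times S^1$ whose charges have absolute value $k$.

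The intersection matrix $\left(\begin{smallmatrix}-k&1\\1&-k\end{smallmatrix}\right)$ is negative definite, so $M$ is the link of a normal surface singularity \cite{Gra}. By Neumann \cite{Neu}, $\pi_1M$ has no nonabelian closed surface subgroup. Hence no finite cover of $M$ fibers over the circle, and so $\pi_1M$ does not virtually embed in a right-angled Artin group (see \cite{Liu}). Neither of the constructions recalled in the introduction applies to $M$.

Inequality \eqref{eq:small} already holds in $M$, so only the two double covers from Proposition \ref{prop:balanced} are needed. They give a balanced plumbing with four blocks, each having genus $2g-1$, two boundary tori, and charge $\pm2k$. Therefore a subgroup of index $4$ in $\pi_1M$ embeds in $\I(\Sigma_{59})$, for all such $g$ and $k$.
\end{example}

\begin{example}[Finite index is needed for the Torelli group]\label{ex:splice}
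Glue two trefoil exteriors by a map that exchanges meridians and longitudes. The result $M$ is a graph manifold and an integral homology sphere, so $\pi_1M$ is perfect. Torelli groups are residually nilpotent \cite{BL}, so every homomorphism from $\pi_1M$ to a Torelli group is trivial. Nevertheless, $\pi_1M$ embeds in the mapping class group of a closed surface by Theorem \ref{thm:main}, and a finite-index subgroup embeds in $\I(\Sigma_{59})$ by Theorem \ref{thm:graph}.
\end{example}

\begin{thebibliography}{BFHZ25}

\bibitem[AFW12]{AFW}
M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, arXiv:1205.0202. Expanded version: EMS Series of Lectures in Mathematics, 2015. Item numbers refer to the arXiv version.

\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

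\bibitem[Ali02]{Ali}
E.~Alibegovi\'c, \emph{Translation lengths in $\Out(F_n)$}, Geom. Dedicata \textbf{92} (2002), 87--93.

\bibitem[Bau62]{Bau}
G.~Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962), 423--438.

\bibitem[BFH04]{BFH}
M.~Bestvina, M.~Feighn and M.~Handel, \emph{Solvable subgroups of $\Out(F_n)$ are virtually abelian}, Geom. Dedicata \textbf{104} (2004), 71--96.

\bibitem[BFHZ25]{BFHZ}
J.~Belk, F.~Fournier-Facio, J.~Hyde and M.~C.~B. Zaremsky, \emph{Boone--Higman embeddings of $\Aut(F_n)$ and mapping class groups of punctured surfaces}, arXiv:2503.21882.

\bibitem[BL94]{BL}
H.~Bass and A.~Lubotzky, \emph{Linear-central filtrations on groups}, Contemp. Math. \textbf{169} (1994), 45--98.

\bibitem[BLM83]{BLM}
J.~S. Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. \textbf{50} (1983), 1107--1120.

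\bibitem[Bri13]{Bri}
M.~R. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. \textbf{20} (2013), 203--212; arXiv:1205.5416.

\bibitem[CLM12]{CLM}
M.~Clay, C.~J. Leininger and J.~Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. \textbf{6} (2012), 249--278.

\bibitem[CW04]{CW}
J.~Crisp and B.~Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. \textbf{4} (2004), 439--472.

\bibitem[DW12]{DW}
P.~Derbez and S.~Wang, \emph{Graph manifolds have virtually positive Seifert volume}, J. Lond. Math. Soc. (2) \textbf{86} (2012), 17--35.

\bibitem[EE69]{EE}
C.~J. Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem[FM12]{FM}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Mathematical Series 49, Princeton University Press, 2012.

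\bibitem[Gra62]{Gra}
H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

\bibitem[HS13]{HS}
D.~Hume and A.~Sisto, \emph{Embedding universal covers of graph manifolds in products of trees}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3337--3340.

\bibitem[Joh83]{Joh}
D.~Johnson, \emph{The structure of the Torelli group I: a finite set of generators for $\mathcal I$}, Ann. of Math. (2) \textbf{118} (1983), 423--442.

\bibitem[KL98]{KL}
M.~Kapovich and B.~Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998), 841--852.

\bibitem[Kob12]{Kob}
T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012), 1541--1590.

\bibitem[Lee95]{Leeb}
B.~Leeb, \emph{3-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. \textbf{122} (1995), 277--289.

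\bibitem[Liu13]{Liu}
Y.~Liu, \emph{Virtual cubulation of nonpositively curved graph manifolds}, J. Topol. \textbf{6} (2013), 793--822.

\bibitem[LW97]{LW}
J.~Luecke and Y.-Q. Wu, \emph{Relative Euler number and finite covers of graph manifolds}, in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 80--103.

\bibitem[Neu01]{Neu}
W.~D. Neumann, \emph{Immersed and virtually embedded $\pi_1$-injective surfaces in graph manifolds}, Algebr. Geom. Topol. \textbf{1} (2001), 411--426.

\bibitem[PW18]{PW}
P.~Przytycki and D.~T. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. \textbf{31} (2018), 319--347.

\bibitem[Sco73]{Scott73}
G.~P. Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) \textbf{7} (1973), 246--250.

\bibitem[Sco83]{Scott83}
G.~P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

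\bibitem[Ser80]{Serre}
J.-P. Serre, \emph{Trees}, Springer-Verlag, 1980.

\bibitem[Sha79]{Sha}
P.~B. Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra \textbf{15} (1979), 187--197.

\bibitem[Wis26]{Wise}
D.~T. Wise, \emph{Linearity of graph manifold groups}, arXiv:2610.13801.

\bibitem[WY26]{WY}
X.~Wu and S.~Ye, \emph{3-manifold groups are linear}, arXiv:2610.17608.

\end{thebibliography}
\end{document}
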